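# Makespan on Identical Machines in Time $2^{O(1/\varepsilon)}+O(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $(1+\varepsilon)$-approximation for makespan minimization on identical machines in time $2^{O(1/\varepsilon)}+O(n)$. This removes all logarithmic factors from the exponent. For uniformly related machines we obtain time $2^{O((1/\varepsilon)\log(1/\varepsilon))}+O(n)$. We also give a reason for the difference. For a class of sparse CNF formulas whose incidence graphs include expanders, accuracy $\varepsilon$ suffices to encode $\Omega(1/\varepsilon)$ variables on identical machines, and $\Omega((1/\varepsilon)\log(1/\varepsilon))$ variables on uniform machines.

## 1. Introduction

In the problem $Q\|C_{\max}$, we assign $n$ jobs of sizes $p_j$ to $m\le n$ machines of speeds $s_i$. The goal is to minimize the *makespan*, the largest ratio of a machine's load to its speed. The case of equal speeds is $P\|C_{\max}$.

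### Previous work

Hochbaum and Shmoys [9] gave polynomial-time approximation schemes for both problems. Later schemes run in time $2^{O(f)}+\mathrm{poly}(n)$, with $f$ as follows. Here $\ell=\log(1/\varepsilon)$.

| Source | Identical | Uniform |
|---|---|---|
| Jansen [10] | $\ell^3/\varepsilon^2$ | $\ell^3/\varepsilon^2$ |
| Jansen, Klein, Verschae [11] | $\ell^4/\varepsilon$ | $\ell^4/\varepsilon$ |
| Jansen, Rohwedder [12] | $\ell^2/\varepsilon$ | |
| Berndt, Deppert, Jansen, Rohwedder [3] | $\ell\log\ell/\varepsilon$ | |
| Berndt, Brinkop, Jansen, Mnich, Stamm [2] | | $\ell^3\log\ell/\varepsilon$ |
| **This paper** | $1/\varepsilon$ | $\ell/\varepsilon$ |

Chen, Jansen and Zhang [6] reduced 3-SAT with $s$ clauses to $P\|C_{\max}$ with $1/\varepsilon=O(s^{1+\delta})$, for any fixed $\delta>0$. This excludes $f=(1/\varepsilon)^{1-\delta}$ under the Exponential Time Hypothesis. Two recent preprints refute that hypothesis [7, 14], but the lower bound survives under the weaker Satisfiability Hypothesis [13, 15].

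The preprint [15] also gives a scheme for uniform machines. We have seen only excerpts of its lower-bound section. We therefore cannot compare running times with it, and we claim no priority over it for Theorem 2.

### Results

The paper [2] points out two gaps: one between the known exponents and $1/\varepsilon$, and one between identical and uniform machines. Our main theorem closes the first gap for identical machines.

**Theorem 1.** $P\|C_{\max}$ has a deterministic $(1+\varepsilon)$-approximation algorithm with running time $2^{O(1/\varepsilon)}+O(n)$.

**Theorem 2.** $Q\|C_{\max}$ has a deterministic $(1+\varepsilon)$-approximation algorithm with running time $2^{O((1/\varepsilon)\log(1/\varepsilon))}+O(n)$.

The third theorem addresses the second gap. A *$\kappa$-monotone formula of size $N$* is a CNF formula with at most $N$ ordered variables and at most $N$ ordered nonempty clauses, together with a partition of its variable–clause incidences into $\kappa$ order-preserving matchings. For a suitable constant $\kappa$ the incidence graph can be an expander [4], and so can have treewidth $\Omega(N)$.

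**Theorem 3.** Fix $\kappa$. From a $\kappa$-monotone formula of size $N$, one can compute in time $2^{O(N^{0.9})}$ a number $\varepsilon$ and a list of scheduling instances with the following property. If the formula is satisfiable, some instance has optimum at most $1$. Otherwise every instance has optimum greater than $1+\varepsilon$. This can be done

- (a) with identical machines and $1/\varepsilon=O(N)$;
- (b) with uniform machines and $1/\varepsilon=O(N/\log N)$.

Thus Theorems 1 and 2 both correspond to time $2^{O(N)}$ for the same satisfiability problem. Extending Theorem 1 to uniform machines would solve that problem in time $2^{O(N/\log N)}$, and we know of no such algorithm. Theorem 3 also sharpens the bound of [6] to $1/\varepsilon=O(s\log s)$ on identical machines and $1/\varepsilon=O(s)$ on uniform machines, by a subexponential-time reduction (Section 4.4).

Theorem 3 does not prove our exponents optimal. In view of [7, 14], time $2^{o(1/\varepsilon)}+\mathrm{poly}(n)$ may be possible for identical machines, and we leave this open. None of our proofs uses those preprints.

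### The idea behind Theorem 1

Geometric rounding leaves $\Theta(\ell/\varepsilon)$ job sizes, which is already too many. We use two observations.

1. Individual sizes need not be preserved. It suffices to preserve, within short intervals of sizes, the sum of the $y$ smallest jobs. This is a convex function of $y$, and the error in approximating it by chords is of second order.
2. Many sizes can still remain when their multiplicities grow rapidly. But if a solution is built one binary digit at a time, only a few of these sizes matter at each digit.

**Conventions.** We assume $\varepsilon\le1/2$. Logarithms are binary. Arithmetic on input numbers, including floors and integer logarithms, has unit cost. Notation is local to each section.

## 2. Identical machines

### 2.1 Blocks

Normalize so that $\max(p_{\max},\sum_jp_j/m)=1/2$. List scheduling gives $1/2\le \mathrm{OPT}\le1$. Let $U=2^K$ be the least power of two with $U\ge64/\varepsilon$. Set aside all jobs of size at most $1/U$.

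For $0\le k<K$, *scale $k$* is the interval $(2^{-k-1},2^{-k}]$. Its *grid sizes* are the $U$ multiples of $2^{-k-1}/U$ that it contains. Round each job up to a grid size, which loses a factor of at most $1+1/U$. A *list* is a multiset of grid sizes.

Divide scale $k$ into $U/2^k$ *blocks* of $2^k$ consecutive grid sizes. For a block $b$ of scale $k$, put
$$w_b=2^k,\qquad u_b=2^{-k-1}/U .$$
There are fewer than $2U$ blocks. Sizes in one block differ by less than $w_bu_b<1/U$. Every size in $b$ exceeds $Uu_b=1/(2w_b)$. All grid sizes are multiples of $U^{-2}$.

A *$T$-configuration* is a list, possibly empty, with sum at most $T$. For $T\le2$ it has at most $2^{k+2}$ jobs of scale $k$. The number of $T$-configurations is then at most
$$\prod_{k<K}\binom{U+2^{k+2}}{2^{k+2}}\le \exp\Big(\sum_{k<K}O\big(2^k(K-k)\big)\Big)=2^{O(U)}. \tag{1}$$

The *profile* of a machine is the vector counting its jobs in each block. For a list $p$, let $F^p_b(y)$ be the sum of its $y$ smallest jobs in block $b$.

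### 2.2 Only the functions $F_b$ matter

The next lemma is a form of the slot rounding of Buchem, Rohwedder, Vredeveld and Wiese [5]. We give a proof in the style of the Goldberg–Tarjan push–relabel method.

**Lemma 4.** Prescribe a profile for each machine, so that the profiles sum to the block counts of a list $p$. For a set $S$ of machines, let $y_b(S)$ be their total prescribed count in block $b$. Suppose that
$$\sum_bF_b^p(y_b(S))\le T|S|\quad\text{for every }S. \tag{2}$$
Then $p$ has a schedule with these profiles and makespan at most $T+1/U$. It can be found in time polynomial in $U$ and the numbers of jobs and machines.

*Proof.* Start with any assignment having the given profiles, and give every machine label $0$. A job carries the label of its machine. We maintain this invariant: if $j,j'$ lie in one block and $p_j>p_{j'}$, then $\mathrm{label}(j)\le\mathrm{label}(j')+1$.

While some machine has load above $T+1/U$, let $h$ be its label. If it has a job $j$ for which a smaller job $j'$ of the same block has label $h-1$, swap $j$ and $j'$. Otherwise raise its label by one.

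Raising a label preserves the invariant because no swap was available. A swap preserves it too. A job of that block larger than $j$ is larger than $j'$, so has label at most $h$. A job of that block smaller than $j'$ is smaller than $j$, so has label at least $h-1$.

A machine loses load only when its load exceeds $T+1/U$, and it then loses less than $1/U$. So every machine with a positive label has load above $T$.

Suppose a label reaches $m+1$. Then some value $g\in\{1,\dots,m\}$ is not a label. By the invariant, the set $S$ of machines with labels above $g$ holds the smallest jobs of every block. Its total load equals the left side of (2), yet exceeds $T|S|$. This is a contradiction.

Hence labels are raised at most $m^2$ times. The nonnegative potential $\sum_j\mathrm{label}(j)p_j$ grows by at most $n$ per raise and falls by at least $U^{-2}$ per swap. This bounds the running time. ∎

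**Lemma 5.** Let lists $p,q$ have equal block counts, and suppose $F_b^p(y)\le F_b^q(y)+\lambda u_by$ for all $b,y$, where $\lambda\ge0$. If $q$ has a schedule of makespan at most $T$, then $p$ has a schedule with the same profiles and makespan at most $(1+\lambda/U)T+1/U$.

*Proof.* In the schedule of $q$, the load of a set $S$ is at least $\sum_bF_b^q(y_b(S))$. It is also at least $U\sum_bu_by_b(S)$. So (2) holds with $(1+\lambda/U)T$ in place of $T$. ∎

**Lemma 6.** For every list $p$ there is a list $q$ with the same block counts such that, in every block $b$:

1. $|F_b^p(y)-F_b^q(y)|\le2u_by$ for all $y$;
2. for each integer $r\ge0$, the jobs of $q$ whose ranks in the block lie in $[2^r,2^{r+1})$ have at most $5\sqrt{w_b}$ distinct sizes.

The multiplicities of $q$ can be computed from those of $p$ in time $\mathrm{poly}(U,\log n)$.

*Proof.* Let $p_1\le p_2\le\cdots$ be the jobs of the block, and write $u=u_b$, $w=w_b$. Group the ranks $j\in[2^r,2^{r+1})$ by the pair
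$$\big(\lfloor j\sqrt w/2^r\rfloor,\ \lfloor p_j/(u\sqrt w)\rfloor\big).$$
Each coordinate is nondecreasing in $j$ and takes at most $\sqrt w+2$ values. So there are at most $2\sqrt w+3\le5\sqrt w$ groups, each an interval of ranks. Replace every job by the average of its group, rounded down to a multiple of $u$. The sequence stays sorted and stays in the block.

Before rounding down, only the group containing rank $y$ affects $F_b(y)$, and only if $y$ is not its last rank. At most $2^r/\sqrt w$ terms then contribute, each changing by at most $u\sqrt w$. The total change is at most $2^ru\le uy$. Rounding down changes the sum by at most a further $uy$.

There are $\mathrm{poly}(U,\log n)$ groups, and their endpoints and averages can be computed from the multiplicities. ∎

### 2.3 The configuration program with soft constraints

From now on $p$ is the rounded input and $q$ is the list from Lemma 6. Call the sizes occurring in $q$ *atoms*. Let $n_b$ be the number of jobs of $q$ in block $b$. For an atom $a$ in block $b$, put $w_a=w_b$, and let $N_a\ge1$ be the number of jobs of $q$ in that block with size at most $a$.

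Fix $T\le2$. In this subsection, configurations are $T$-configurations consisting of atoms. For a multiset $X$ of configurations, define $n_b(X)$ and $N_a(X)$ in the same way from all the jobs in $X$. Since sizes in $b$ exceed $1/(2w_b)$,
$$\sum_b n_b(X)/w_b\le4|X|. \tag{3}$$
Call $X$ *balanced* if $|X|=m$ and $n_b(X)=n_b$ for all $b$.

**Proposition 7.** In time $2^{O(U)}(\log n)^{O(1)}$ one can either correctly report that $q$ has no schedule of makespan at most $T$, or find a balanced $X$ with
$$N_a(X)\le(1+12/w_a)N_a\quad\text{for all atoms }a. \tag{4}$$

We divide the error allowed in (4) among the binary digits $h\ge0$. Put $\eta_h(a)=\sqrt{2^hN_a}/w_a$ if $2^h\le N_a$, and $\eta_h(a)=0$ otherwise. Summing a geometric series gives
$$\sum_h\eta_h(a)\le4N_a/w_a. \tag{5}$$

For an integer $i\ge1$, an *$i$-budget* is a nonnegative integer vector $D=(D_b)$ with $\sum_bD_b/w_b\le4\cdot2^iU$. Given $(h,i,D)$, call an atom $a$ in block $b$ *watched* if
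$$N_a\le2^hR_b,\qquad\text{where } R_b=4^iw_b^2(1+D_b)^2 .$$
Directly from this definition,
$$2^hD_b\le2^{-i}\eta_h(a)\quad\text{for every unwatched atom }a\text{ in }b. \tag{6}$$

The *signature* of a multiset $Y$ consists of $|Y|$, all the $n_b(Y)$, and the $N_a(Y)$ for watched $a$. Signatures are additive. Call $Y$ *admissible* if $2^hN_a(Y)\le13N_a$ for all watched $a$.

**Lemma 8.** There are $2^{O(iU)}$ $i$-budgets. For fixed $(h,i,D)$, the admissible multisets $Y$ give $2^{O(i^2U)}$ distinct vectors $(N_a(Y))_{a\text{ watched}}$. The implied constants are absolute.

*Proof.* Scale $k$ has $U/2^k$ blocks, and the average of $D_b$ over them is at most $2^{i+2k+2}$. The number of nonnegative integer vectors of length $d$ and average at most $A$ is at most $(e(1+A))^d$. So the logarithm of the number of budgets is at most $\sum_k(U/2^k)\,O(i+k)=O(iU)$.

For the second claim, a watched atom with $N_a<2^h/13$ has $N_a(Y)=0$. Every other watched atom in $b$ has $N_a\in[2^h/13,\,2^hR_b]$, and $N_a(Y)\le13R_b$. The job of rank $N_a$ has size $a$, so Lemma 6 shows that there are $O(\sqrt{w_b}\log R_b)$ such atoms. The logarithm of the number of vectors is therefore
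$$O\Big(\sum_b\sqrt{w_b}\,\log^2R_b\Big).$$
In scale $k$ we have $\log^2R_b=O((i+k)^2+\ln^2(e+D_b))$. The function $\ln^2(e+x)$ is concave for $x\ge0$. Jensen's inequality in each scale bounds the sum by
$$\sum_k\frac U{2^k}\,2^{k/2}\,O((i+k)^2)=O(i^2U).\qquad∎$$

Every nonnegative integer vector below a budget is a budget. Hence also $\prod_b(D_b+1)=2^{O(iU)}$.

The next proof applies the exchange argument of Eisenbrand and Shmonin [8] to signatures.

**Lemma 9.** There is an absolute constant $i_0\ge1$ such that the following holds with $t=2^{i_0}U$ and $H=\lfloor\log m\rfloor$. If $q$ has a schedule of makespan at most $T$, then there are multisets $Z_0,\dots,Z_H$, each of at most $t$ configurations, such that $X=\sum_h2^hZ_h$ is balanced and $N_a(X)\le(1+4/w_a)N_a$ for all $a$.

*Proof.* Start with $Z_0$ equal to the schedule and all other $Z_h$ empty. Process $h=0,1,\dots$ in order. For each $h$, run phases with decreasing index $i$, starting from a sufficiently large index and ending with $i=i_0+1$. Phase $(h,i)$ starts with $|Z_h|\le2^iU$ and ends with $|Z_h|\le2^{i-1}U$.

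We will show that this phase keeps $X$ balanced and never raises $N_a(X)$ by more than $2^{-i}\eta_h(a)$ in total. By (5), the claimed bound on $N_a(X)$ then holds at all times. In particular, every subset of $Z_h$ is admissible.

At the start of the phase, fix $D_b=n_b(Z_h)$. This is an $i$-budget by (3). By Lemma 8, the subsets of $Z_h$ have at most $2^{ci^2U}$ signatures, for an absolute constant $c$. Choose $i_0$ so that $ci^2\le2^{i-1}$ for all $i>i_0$.

Regard the members of $Z_h$ as distinct objects. While $|Z_h|>2^{i-1}U$, two different subsets have the same signature. Removing their intersection gives disjoint nonempty subsets $Y,Y'$ with equal signatures. Delete both from $Z_h$, and add $Y$ to $Z_{h+1}$.

This keeps $X$ balanced and preserves $N_a(X)$ for watched atoms. The sets $Y$ used during the phase are disjoint. So for an unwatched atom in block $b$, the total increase is at most $2^hD_b$, and (6) applies.

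Finally, $|X|=m$ forces $Z_h$ to be empty for $h>H$. ∎

*Proof of Proposition 7.* Put $i=i_0+2$ and
$$\beta_h(a)=(1+4/w_a)N_a+2\sum_{g\ge h}\eta_g(a).$$
By (5), $\beta_h(a)\le(1+12/w_a)N_a\le13N_a$.

**Algorithm.** We build tables $\mathcal T_h$ of multisets, stored by their multiplicities. Let $\mathcal T_{H+1}=\{\emptyset\}$. For $h=H,\dots,0$ and every $i$-budget $D$, do the following, using signatures for $(h,i,D)$.

1. Consider the admissible multisets $Z$ with $|Z|\le t$ and $n_b(Z)\le D_b$ for all $b$. Find one representative of each signature among them. These conditions depend only on the signature and pass to subsets, so this can be done by adding one configuration at a time.
2. Form all $Y=2Y'+Z$, where $Y'\in\mathcal T_{h+1}$ and $Z$ is a representative. Keep those that satisfy, for all $a$ and $b$,
$$0\le m-2^h|Y|\le2^ht,\qquad 0\le n_b-2^hn_b(Y)\le2^hD_b,$$
$$2^hN_a(Y)\le\beta_{h+1}(a)+\eta_h(a).$$
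3. Add one kept multiset of each signature to $\mathcal T_h$.

Output a balanced member of $\mathcal T_0$ if there is one. Otherwise report that no schedule exists. Any output satisfies (4).

**Running time.** Kept multisets are admissible. For fixed $D$, the value $|Y|$ has at most $t+1$ possibilities and $n_b(Y)$ has at most $D_b+1$. By Lemma 8, every table and every set of representatives has size $2^{O(U)}$. Together with (1), this gives the stated time.

**Completeness.** Take $Z_0,\dots,Z_H$ from Lemma 9, and let $L_h=\sum_{g<h}2^gZ_g$. Then $|L_h|\le2^ht$. We claim that for each $h$ there is $Y\in\mathcal T_h$ such that
$$2^hY+L_h\text{ is balanced, and }N_a(2^hY+L_h)\le\beta_h(a)\text{ for all }a .$$
This holds for $h=H+1$. Suppose $Y'$ witnesses it for $h+1$. Take $D_b=\lceil n_b(L_{h+1})/2^h\rceil$. By (3), $\sum_bD_b/w_b\le8t+2U$, so $D$ is an $i$-budget.

The multiset $Z_h$ meets the conditions of step 1. Let $Z$ be its representative. Replacing $Z_h$ by $Z$ in $2^{h+1}Y'+L_{h+1}$ preserves balance and all watched counts. It raises an unwatched count by at most $2^hD_b\le\eta_h(a)$. Hence $2Y'+Z$ is kept in step 2.

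Let $Y$ be the stored multiset with the same signature. Then $2^hY+L_h$ is balanced, and its watched counts are at most $\beta_{h+1}(a)$. For an unwatched atom, the last test of step 2 and (6) give
$$N_a(2^hY+L_h)\le\beta_{h+1}(a)+\eta_h(a)+2^hD_b\le\beta_h(a).$$
This proves the claim. Since $L_0$ is empty, $\mathcal T_0$ contains a balanced multiset. ∎

### 2.4 Proof of Theorem 1

By Lemmas 5 and 6, $q$ has a schedule of makespan at most
$$(1+2/U)(1+1/U)\,\mathrm{OPT}+1/U\le\mathrm{OPT}+5/U .$$
Run Proposition 7 for $T=1/U,2/U,\dots$ until it returns some $X$. This happens with $T\le\mathrm{OPT}+6/U\le3/2$.

Let $q'$ be the list of all jobs in $X$. If $a_1<\dots<a_r$ are the atoms of block $b$, then
$$F_b^q(y)=ya_1+\sum_{j<r}(a_{j+1}-a_j)\max(0,\,y-N_{a_j}).$$
The same formula with $N_{a_j}(X)$ gives $F_b^{q'}(y)$. A term can decrease only if $N_{a_j}<y$, and by (4) its maximum then decreases by at most $12y/w_b$. Since $a_r-a_1\le w_bu_b$,
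$$F_b^p(y)\le F_b^q(y)+2u_by\le F_b^{q'}(y)+14u_by .$$
By Lemma 5, $p$ has a schedule with the profiles of $X$ and makespan at most $T'=T+22/U\le2$.

To construct a schedule quickly, solve a linear program with one variable $x_C\ge0$ for each $T'$-configuration $C$ of grid sizes. Its equations prescribe the number of jobs of each size, as in $p$, and the number of machines of each profile, as in $X$. We have just shown that it is feasible. By (1) it can be solved in time $2^{O(U)}(\log n)^{O(1)}$.

Give configuration $C$ to $\lfloor x_C\rfloor$ machines. Only $2^{O(U)}$ machines and jobs remain. For each profile, share the fractional parts of its variables equally among its remaining machines. This assigns the remaining jobs fractionally, with the correct profiles and with loads at most $T'$. A fractional selection of $y$ jobs weighs at least as much as the $y$ smallest jobs. So (2) holds for the remainder, and Lemma 4 schedules it in time $2^{O(U)}$.

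The makespan is at most $T'+1/U\le\mathrm{OPT}+29/U\le(1+\varepsilon)\mathrm{OPT}$. Finally, pass once through the machines, adding set-aside jobs to each until its load is at least $1/2$. All jobs get placed, because the average load is at most $1/2$. A machine receiving such a job ends with load at most $1/2+1/U$.

The total time is $O(n)+2^{O(U)}(\log n)^{O(1)}$. By $xy\le x^2+y^2$, this is $2^{O(1/\varepsilon)}+O(n)$. ∎

## 3. Uniformly related machines

We use the grid of [3], the virtual machines of [2], and the halving method of [12]. The new point is that each depth of the halving needs to track only $O(\log(1/\varepsilon)+\log\log n)$ scales. We need one classical result.

**Beck–Fiala theorem [1].** Real vectors of $\ell_1$-norm at most $t$ can be given signs so that their signed sum has $\ell_\infty$-norm at most $2t$.

### 3.1 A sparse integer program

Let $U=\Theta(1/\varepsilon)$ be an integer with $U\ge16$. The *grid* consists of the numbers $\mu2^e$ with integers $e$ and $U\le\mu<2U$. Put all jobs smaller than $p_{\max}/(nU)$ on a fastest machine, and round the other sizes and the speeds up to the grid. This costs a factor $1+O(1/U)$.

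The optimum of the rounded instance lies between $p_{\max}/s_{\max}$ and $n$ times that value. We try $O(U\log n)$ geometrically spaced targets $T$ covering this range, and use the least one that succeeds.

For a target $T$, give machine $i$ the *capacity* $c_i$ obtained by rounding $(1+16/U)Ts_i$ up to the grid. Let $\mathcal A$ be the set of grid points from the smallest job to the largest capacity, and drop machines whose capacity lies below this range. Then $d=|\mathcal A|=O(U\log(nU))$. Let $n_a$ and $m_a$ count the jobs of size $a$ and the machines of capacity $a$.

An *operation* has an input $c\in\mathcal A$ and zero, one or two outputs in $\mathcal A$. Each output is smaller than $c$, and their sum is at most $c$. For a multiset $Y$ of operations, let $(AY)_a$ be the number of inputs equal to $a$ minus the number of outputs equal to $a$. The columns of $A$ have $\ell_1$-norm at most $3$. Put
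$$b_a=m_a-n_a,\qquad C(\theta)=\sum_{i:\,c_i\ge\theta}c_i,\qquad V(\theta)=C(\theta)/\theta .$$
The function $V$ is nonincreasing.

**Lemma 10.** If makespan $T$ is feasible, there is $X$ with $AX=b$ in which, for every $\theta>0$, at most $dV(\theta)$ operations have input at least $\theta$.

*Proof.* Consider the jobs on one machine. Two grid points $\mu2^e$ and $\mu'2^e$ with $\mu\equiv\mu'\pmod2$ sum to a grid point. Merge such pairs as long as possible. The remaining sizes $a_1\le\dots\le a_r$ include at most two for each exponent $e$. So their partial sums satisfy $S_j\le8a_j$.

Merge these sizes in increasing order, rounding up to the grid after each step. By induction, the accumulated error after $a_j$ is at most $16S_j/U$. Indeed, the number being rounded is at most $2S_j$, so the new error is at most $2S_j/U\le16a_j/U$. The final size is thus at most $c_i$.

Reverse the merges, adding an operation with one or no output at the root if needed. This gives a tree of operations that turns $c_i$ into the jobs of machine $i$. The union $X$ over all machines satisfies $AX=b$.

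In the tree of machine $i$, the nodes of size at least $\theta$ form a subtree, which is empty if $c_i<\theta$. It has at most $c_i/\theta$ leaves and at most $d$ nodes on each path from the root. The bound follows. ∎

### 3.2 Halving with a moving window

Sort the operations of $X$ by nonincreasing input and pair consecutive ones. Apply Beck–Fiala to the differences of paired columns, together with a possible unpaired column. This splits $X=X'+X''$ so that each pair is separated and $\|AX'-AX/2\|_\infty\le6$.

Repeat recursively. Every part $Y$ at depth $h$ then satisfies
$$\|AY-b/2^h\|_\infty\le12 ,$$
and has at most $\lceil dV(\theta)/2^h\rceil$ operations with input at least $\theta$.

Put $R=24d^2U$. At depth $h$, call $a\in\mathcal A$ *rare* if $dV(a)\le2^h$, and *watched* if $dV(Ra)\le2^h$. Rare sizes are watched, and a size watched at depth $h$ is watched at depth $h+1$. The *signature* of $Y$ is the restriction of $AY$ to the watched sizes. Call it *valid* if
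$$|(AY)_a-b_a/2^h|\le12\ \text{ for all watched }a,\qquad \sum_{a\text{ rare}}|(AY)_a|\le3 .$$

Every part at depth $h$ has a valid signature, because it has at most one operation with a rare input, and no other operation touches a rare size.

If $a$ and $a'$ are both watched and not rare, then $V(Ra')<V(a)$, so $a<Ra'$. There are thus $O(U\log R)$ such sizes. Hence the number of valid signatures is at most $(2d+1)^3\,25^{O(U\log R)}=2^{O(U\log R)}$.

Choose $H=O(\log(nU))$ so that every size is rare at depth $H$. Parts at that depth contain at most one operation. Let $\mathcal T_H$ consist of the multisets of at most one operation that have valid signatures. For $h<H$, form all sums of two members of $\mathcal T_{h+1}$, and store one for each valid signature in $\mathcal T_h$.

By induction, the signature of every part at depth $h$ occurs in $\mathcal T_h$. So if $T$ is feasible, some $Y\in\mathcal T_0$ has $(AY)_a=b_a$ for all $a$ watched at depth $0$. We say that $T$ *succeeds* if there is such a $Y$.

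Any such $Y$ satisfies
$$|(AY)_a-b_a|\le24\,d\,V(Ra)\quad\text{for all }a\in\mathcal A. \tag{7}$$
To see this, let $h$ be the least depth at which $a$ is watched. If $h=0$, there is no error. Otherwise $2^h<2dV(Ra)$, and $Y$ is a sum of $2^h$ members of $\mathcal T_h$, each contributing an error of at most $12$.

### 3.3 Proof of Theorem 2

It remains to turn $Y$ into a schedule. For each $a$, keep a list of nonempty bundles of jobs, each of total size at most $a$. Initially it contains the single jobs of size $a$.

Process the operation types of $Y$ by increasing input. For a type with multiplicity $y$, take $y$ bundles from the list of each output, or all that remain if there are fewer. Unite bundles from the two outputs pairwise where possible. Append the at most $y$ resulting bundles to the list of the input.

List $a$ receives all its bundles before any are taken from it. By (7), it ends with at most
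$$\max(0,\,n_a+(AY)_a)\le m_a+24dV(Ra)$$
bundles. Place up to $m_a$ of them on the machines of capacity $a$, one each. Call the rest *surplus*.

The surplus from all lists $a'\ge a$ has total size at most $24d^2C(Ra)/R=C(Ra)/U$. Go through the surplus by decreasing $a$ and through the machines by decreasing capacity. Move on from machine $i$ once it has received surplus exceeding $c_i/U$. By the volume bound, a bundle from list $a$ lands on a machine with $c_i\ge Ra$. Each machine therefore receives surplus at most $2c_i/U$. The makespan is $(1+O(1/U))T$.

This construction is performed once. It makes at most $n$ unions. If lists are stored as sequences of array segments, all other moves between lists cost $\mathrm{poly}(d)$ in total.

The overall time is $O(n)+2^{O(U(\log U+\log\log n))}$. The second term is $2^{O(U\log U)}$ if $\log n\le U^2$, and it is $O(n)$ otherwise. ∎

## 4. Encoding satisfiability

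We first write the formula as a system of linear equations that is banded apart from a few unknowns. Each of these few unknowns carries many bits. We then place different parts of the system at different machine speeds. Constants in this section depend only on $\kappa$, and we may assume that $N$ is large.

### 4.1 The equations

Let $S\ge2$ be even, with $S=O(\log N)$. Split the variables into $S/2$ consecutive groups of size at most $\lceil2N/S\rceil$, called *levels* $0,\dots,S/2-1$. Split the clauses likewise into levels $S/2,\dots,S-1$.

Cut each matching into *words*. A word is a run of at most $L=\lceil N^{4/5}\rceil$ consecutive incidences whose variables lie in one level and whose clauses lie in one level. Since the matchings preserve order, $O(N^{1/5})$ words suffice. Give each word one *port* in every level from its variable level to its clause level. There are $t=O(N^{1/5}\log N)$ ports.

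Lay out each level on positions $1,2,\dots$, with its variables or clauses in order, one per position. Each port gets its own position. If its word has variables (or clauses) in this level, the port goes after the last of them and before the next variable (or clause) of the level. All other ports go at the end.

Let $B$ be the constant defined in Section 4.2. Insert idle positions before ports to ensure:

> (∗) The value $v+Bv'$ determines the pair $(v,v')$, where $v$ is the position of a port in level $l$ and $v'$ is the position of a port in level $l+1$.

If we build the levels in increasing order, each from left to right, a new port must avoid at most $t^3$ positions. So all positions are at most $P=\lceil2N/S\rceil+t+t^4=\Theta(N/S)$.

Introduce the following bounded integer unknowns and equations.

- Each variable has a bit, and each incidence has a copy bit at its clause. The equation at a clause says that the number of true literals, evaluated on the copies, equals $1$ plus a slack in $[0,\kappa]$.
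- On each of its two sides, a word has accumulators $z_v\in[0,2^L]$. They run from its first position to the position just before its port. The equation at $v$ is $z_v=2z_{v-1}+\text{bit}$ if $v$ carries a bit of the word, and $z_v=z_{v-1}$ otherwise. At the first position, read $z_{v-1}$ as $0$.
- Consecutive ports of a word are joined by a *link* unknown in $[0,2^L]$. Each port has one equation, equating the two links or final accumulators that meet there.

By uniqueness of binary expansions, the system is solvable exactly when the formula is satisfiable.

A position carries at most $\kappa+1$ equations. Give them distinct *slot numbers* from $\{0,\dots,\kappa+1\}$, using $0$ exactly for port equations. Call an unknown *local* if it is not a link. A local unknown occurs only at two consecutive positions of one level. The absolute coefficients of any unknown sum to at most $\Delta=\kappa+3$.

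### 4.2 Jobs and machines

Write the system as $\sum_ja_{ej}x_j=b_e$ with $0\le x_j\le M_j$. For equation $e$, create $\sum_j|a_{ej}|M_j$ jobs called *tokens*. Mark
$$b_e+\sum_{j:\,a_{ej}<0}|a_{ej}|M_j$$
of them with $1$ and the rest with $0$. Both counts are nonnegative, since each equation is solvable on its own.

For unknown $j$, create $M_j$ machines. *Option* $o\in\{0,1\}$ for such a machine consists of $|a_{ej}|$ tokens of each equation $e$. They are marked $o$ if $a_{ej}>0$, and $1-o$ otherwise. Giving option $1$ to $x_j$ of these machines and option $0$ to the rest, for every $j$, uses exactly the available tokens if and only if $x$ solves the system.

We now choose sizes that force every machine to take one of its options.

A token has the level and position of its equation. Its *kind* consists of its slot number, the parity of its position, and its mark. A local machine has the level of its equations. A link machine has the lower of its two levels, and its token from the next level is called *upper*. The *pattern* of a machine records the kinds in its two options and which token, if any, is upper.

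The total number $r$ of possible kinds and patterns depends only on $\kappa$. Put $G=(\Delta+2)^2$ and $B=G^r$. Assign distinct numbers $g\in\{1,G,\dots,G^{r-1}\}$ to the kinds and patterns.

Let $\mathrm{tag}(\sigma,o)$ be the sum of $g_\tau$ over the kinds $\tau$ of the tokens in option $o$ of pattern $\sigma$. Let $\pi$ be the sum of the token positions in either option of a machine. In both sums, count an upper token $B$ times.

With $\Lambda=300B^4P$, use these sizes in level $l$:

| Object | Size |
|---|---|
| Token of kind $\tau$ at position $v$ | $B^l(\Lambda+B^2v+g_\tau)$ |
| *Selector* job of type $(\sigma,o)$ | $B^l(\Lambda+g_\sigma-\mathrm{tag}(\sigma,o))$ |
| Capacity (speed) of a machine of pattern $\sigma$ | $B^l(\nu\Lambda+B^2\pi+g_\sigma)$ |

For a local machine, $\nu$ is one more than its number of tokens. For a link machine, $\nu=B+2$. An option together with its selector fills the machine exactly.

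For each level and pattern, create as many selectors as there are machines. Enumerate all ways of splitting these counts between $o=0$ and $o=1$. Keep the instances in which the total job size equals the total capacity. Their number and size are $2^{O(LS)}\le2^{O(N^{0.9})}$. If the system is solvable, one of them has makespan $1$.

### 4.3 Soundness

Put $\varepsilon=1/((B+3)\Lambda)$, and assume
$$2(B(B+3))^S<\Lambda. \tag{8}$$
Consider a schedule of makespan at most $1+\varepsilon$ for one of the instances. A machine of level $l$ exceeds its capacity by less than $B^l$.

Call $B^l\Lambda$ the *nominal size* of a level-$l$ job, and $\nu B^l\Lambda$ the *nominal capacity* of a level-$l$ machine. Each differs from its true value by at most $B^l\Lambda/(100B)$. So a level-$l$ machine holds no job of higher level, except that a link machine may hold one job of level $l+1$.

**Step 1: no job lies on a machine of higher level.** Let $X_l$ count the level-$l$ jobs on machines of higher level, and put $X=\sum_lX_l$. Call a machine *clean* if it holds no job of lower level than its own.

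The load and capacity of a clean level-$l$ machine are multiples of $B^l$, so it does not overflow. The total overflow is therefore at most $XB^S$. The total unused capacity equals the total overflow. So the number $W$ of machines with unused capacity at least $\Lambda/2$ satisfies $W\le2XB^S/\Lambda$.

On a clean level-$l$ machine not counted by $W$, the nominal load and nominal capacity differ by at most $\Lambda/2+B^l\Lambda/10$. Both are multiples of $B^l\Lambda$, so they are equal.

Now consider all machines of level at most $l$. Their total nominal capacity equals the nominal size of all jobs of level at most $l$, plus one level-$(l+1)$ job for each link machine of level $l$. Their nominal load therefore falls short of their nominal capacity by at least $X_lB^l\Lambda$. At most $W+X_0+\dots+X_{l-1}$ machines contribute to this shortfall, each by at most $(B+2)B^l\Lambda$. Hence
$$X_l\le(B+2)(W+X_0+\dots+X_{l-1}).$$
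It follows that $X\le(B+3)^SW\le2(B(B+3))^SX/\Lambda$. By (8), $X=0$.

So every machine is clean and exactly full, and there is no nominal shortfall. The same count shows that every level-$l$ link machine holds one job of level $l+1$. Thus every machine has the intended number of jobs from each level.

**Step 2: the kinds are correct.** Take the equation "load equals capacity" for a level-$l$ machine. Cancel the nominal parts, divide by $B^l$, and reduce modulo $B^2=G^{2r}$. This gives
$$\sum_{i<2r}c_iG^i\equiv0\pmod{G^{2r}},\qquad |c_i|\le\Delta(\Delta+1)+1<G .$$
So all $c_i$ vanish. The digits belonging to patterns show that the machine holds exactly one selector, and that it has the machine's level and pattern. Let its type be $(\sigma,o)$. The digits belonging to kinds show that the tokens have exactly the kinds of option $o$. The original equation now says that their weighted position sum is $\pi$.

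**Step 3: the positions are correct.** A link machine holds two port tokens, and by (∗) they come from the intended ports.

For a local machine, the intended positions lie in some set $\{v,v+1\}$. Every integer $v'$ satisfies $(v'-v)(v'-v-1)\ge0$. The number of tokens and the sum of their positions are as intended. So the sum of their squared positions is at least the intended value, with equality only if all positions lie in $\{v,v+1\}$.

Summed over all machines, the actual and intended sums of squares agree, since both range over all tokens. So equality holds on every machine. Parity and slot number then identify the equation of each token.

Every machine therefore holds one of its options, and the formula is satisfiable.

### 4.4 Proof of Theorem 3

For (b), let $S$ be the largest even number with $(B(B+3))^S\le\sqrt N$. Then $S=\Theta(\log N)$, condition (8) holds for large $N$, and $1/\varepsilon=O(N/\log N)$.

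For (a), take $S=2$. Condition (8) again holds, and the capacities $c_i$ are integers with maximum $c=O(N)$. Replace the machines by identical ones, and add one job of size $3c-c_i$ for each. By integrality, a makespan of at most $3c(1+1/(4c))$ is at most $3c$. Each machine then holds exactly one new job, leaving capacity $c_i$. Take $\varepsilon=1/(4c)$ and divide all sizes by $3c$. ∎

**General 3-SAT.** A 3-CNF formula with $s$ clauses can be made $13$-monotone with size $N=O(s\log s)$, as follows.

Create a layer of new variables, one for each literal occurrence, ordered by original variable. Equate adjacent copies of the same variable. Sort the occurrences by clause using $O(\log s)$ passes of stable binary radix sort. Each pass creates a new layer, joined to the previous layer by equalities. Impose the original clauses on the last layer.

Order the variables by layer and position. Order the equalities, each written as two clauses, by their earlier variable, and put the original clauses last. Each pass is a union of two increasing maps, so six order-preserving matchings cover all passes together. Four more cover the equalities in the first layer, and three cover the original clauses.

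Theorem 3 now gives $1/\varepsilon=O(s\log s)$ on identical machines and $1/\varepsilon=O(s)$ on uniform machines.
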